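\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\OC}{\mathcal{O}_{\mathbb{C}_p}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\Afp}{\mathbb{A}_f^{(p)}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Kir}{\mathrm{Kir}}
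\newcommand{\HT}{\mathrm{HT}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\cts}{\mathrm{cts}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}

\title[Eigenspaces in the completed Kirillov model]{Eigenspaces in the completed Kirillov model and the ordinary Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Hecke eigenspaces in the cuspidal functions on the ordinary Caraiani--Scholze Igusa variety for $\GL_2$ in terms of the Galois representation at $p$. The result covers every prime $p$ and every eigensystem, valued in $\Cp$ or $\Fpbar$, whose global Galois representation is irreducible. For classical forms of weight at least two it proves a conjecture of Howe. For representations that are scalar at $p$, additional logarithmic vectors appear. We deduce these statements from an integral description of Hida's nearly ordinary Hecke algebra in terms of the pseudocharacter of the big Hecke algebra, which holds with no residual hypothesis.
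\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be a prime, and let $\VV_{b}^{\cusp}$ be the cuspidal functions on the ordinary Caraiani--Scholze Igusa formal scheme for $\GL_2$. Howe \cite{Howe} identified $\VV_{b,\Cp}^{\cusp}$ with a completion of the Kirillov model of classical cusp forms. Suppose $\pi=\pi_p\otimes\pi^{(p)}$ is an irreducible representation in the cusp forms of weight $k\geq2$. This identification realizes
\[ W_\pi:=\Hom_{\GL_2(\Afp)}(\pi^{(p)},\VV_{b,\Cp}^{\cusp}) \]
as a space of bounded continuous functions on $\Q_p^\times$. Let $\rho_p$ be the restriction to a decomposition group $G_p$ at $p$ of the Galois representation of $\pi$. Write $\cS(\Q_p^\times,F)$ for the continuous $F$-valued functions that tend to zero at $0$ and at $\infty$. Then \cite[Conjecture 1.2.1]{Howe} predicts
\begin{equation}\label{eq.howe}
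W_\pi=\cS(\Q_p^\times,\Cp)+\sum_{\chi\subset\rho_p}\Cp\cdot 1_{\Z_p}\chi ,
\end{equation}
where the sum is over the characters that are subrepresentations of $\rho_p$. The local-global theorem of \cite[\S1.2]{Howe} places $W_\pi$ between the right-hand side and its enlargement by finitely many functions $1_{\Z_p}\chi\, v_p^a\log^b$. This settles \eqref{eq.howe} when $\rho_p$ is irreducible. The cases of non-classical eigensystems and of coefficients modulo $p$ are raised in \cite[\S8.4]{Howe}.

In this paper we prove \eqref{eq.howe}, and we find and prove the corresponding formula for non-classical eigensystems, in weight one, modulo $p$, and in families.

\subsection{Local-global compatibility}
Fix $N\geq5$ prime to $p$. (The lower bound is harmless, since one can always raise the level.) Let $\VV$ be the part of $\VV_b^{\cusp}$ of tame level $K_1^{(p)}(N)$, and let $\TT$ be the completed Hecke algebra generated by the $T_n$ with $p\nmid n$.

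Let $F$ be $\Cp$ or the discrete field $\Fpbar$, and let $\lambda:\TT\to F$ be a continuous homomorphism. The Kirillov model realizes the $\lambda$-eigenspace $W_\lambda\subseteq\VV\hat\otimes F$ as a space of functions on $\Q_p^\times$. We write $\rho_\lambda:G_\Q\to\GL_2(F)$ for the associated semisimple representation. As in \cite{Howe}, geometric Frobenius at $\ell\nmid Np$ has trace $\lambda(T_\ell)$, and class field theory sends $p$ to a geometric Frobenius.

For a representation $r$ of $G_p$, let $r^{\ab}$ be the largest subrepresentation on which $G_p$ acts through its abelianization. If $r$ is two-dimensional over $F$ and not scalar, let $\cJ(r)$ be the span of the matrix coefficients of $r^{\ab}$, viewed as functions on $\Q_p^\times$. The following table makes this explicit, and its last line defines $\cJ(r)$ when $r$ is scalar.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l}
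r & \cJ(r)\\ \hline
\text{irreducible} & 0\\
\left[\begin{smallmatrix}\chi&*\\0&\chi'\end{smallmatrix}\right]\text{ non-split},\ \chi\neq\chi' & F\chi\\
\chi\oplus\chi',\ \chi\neq\chi' & F\chi\oplus F\chi'\\
\chi\otimes\left[\begin{smallmatrix}1&\eta\\0&1\end{smallmatrix}\right],\ \eta\neq0 & F\chi\oplus F\chi\eta\\
\chi\oplus\chi & F\chi\oplus\chi\cdot\Hom_{\cts}(\Q_p^\times,F)
\end{array}
\]

\begin{maintheorem}\label{main.lg}
Let $p$ be any prime, let $F=\Cp$ or $\Fpbar$, and let $\lambda:\TT\to F$ be a continuous homomorphism such that $\rho=\rho_\lambda$ is irreducible. Then
\[ W_\lambda=\cS(\Q_p^\times,F)\oplus 1_{\Z_p}\cdot\cJ(\rho_p). \]
\end{maintheorem}

When $F=\Cp$ nothing is assumed about the reduction of $\rho$. The irreducibility of $\rho$ itself cannot be dropped (Example \ref{ex.eisenstein}), and we do not compute $W_\lambda$ for reducible $\rho$.

\begin{maincorollary}\label{main.howe}
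Let $\pi^{(p)}$ be an irreducible admissible smooth representation of $\GL_2(\Afp)$ over $\Cp$ that embeds in $\VV_{b,\Cp}^{\cusp}$. If its Galois representation $\rho$ is irreducible, then
\[ \Hom_{\GL_2(\Afp)}(\pi^{(p)},\VV_{b,\Cp}^{\cusp})=\cS(\Q_p^\times,\Cp)\oplus1_{\Z_p}\cdot\cJ(\rho_p). \]
In particular:
\begin{enumerate}
\item Howe's conjecture \eqref{eq.howe} holds for every cuspidal $\pi$ of weight $k\geq2$.
\item For cuspidal $\pi$ of weight one, \eqref{eq.howe} holds unless $\rho_p=\chi\oplus\chi$. In that case $W_\pi/\cS(\Q_p^\times,\Cp)$ has basis $1_{\Z_p}\chi$, $1_{\Z_p}\chi v_p$, $1_{\Z_p}\chi\log$.
\end{enumerate}
\end{maincorollary}

\begin{remark}
The assertion that $1_{\Z_p}\chi\in W_\lambda$ for each $\chi\subset\rho_p$ is a companion forms theorem. Such theorems go back to Gross \cite{Gross} and Coleman--Voloch \cite{CV} modulo $p$; see also \cite{AM} modulo $p^n$. For classical forms of weight $k\geq2$ the assertion is due to Breuil--Emerton \cite{BE}, and this is what gives the lower bound in \cite{Howe}. Under residual hypotheses, such statements also follow from Emerton's local-global compatibility \cite{Emerton}. Generalized eigenforms at weight one points that are scalar at $p$ are studied in \cite{BD,BMP}. Our proof uses none of these results, and no modularity lifting theorem.
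\end{remark}

\subsection{The ordinary Hecke algebra}
Let $\tr:G_\Q\to\TT$ be the pseudocharacter that sends arithmetic Frobenius at $\ell\nmid Np$ to $T_\ell$, and put
\[ E=\TT[G_\Q]\big/\{x:\tr(xg)=0\text{ for all }g\in G_\Q\}. \]
Let $E_p\subseteq E$ be the $\TT$-span of $G_p$, and let $\fa\subseteq E_p$ be the two-sided ideal generated by commutators. Let $\TT^{\ord}$ be Hida's nearly ordinary Hecke algebra of tame level $N$, Eisenstein series included (see \S\ref{ss.hecke}). It is generated over $\TT$ by operators $\gamma_z$, $z\in\Q_p^\times$, with $\gamma_p=U_p$. Write $\sigma_z\in G_p$ for any element corresponding to $z^{-1}$ under class field theory.

\begin{maintheorem}\label{main.hecke}
The right ideal $\fa E$ of $E$ is contained in $E_p$, and $\sigma_z\mapsto\gamma_z$ induces an isomorphism of $\TT$-algebras
\[ E_p/\fa E\xrightarrow{\ \sim\ }\TT^{\ord}. \]
\end{maintheorem}

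There is no localization in this statement and no restriction on $p$. Away from the Eisenstein maximal ideals it determines the whole integral Kirillov model. We write $(-)^\vee$ for the Pontryagin dual and $(-)^*$ for the linear dual.

\begin{maincorollary}\label{main.families}
Let $\fm$ be a maximal ideal of $\TT$ with absolutely irreducible Galois representation, and let $\rho_\fm:G_\Q\to\GL_2(\TT_\fm)$ be its lift. Then
\[ \VV_\fm\otimes\Q_p/\Z_p= C_c(\Q_p^\times,\TT_\fm^\vee)\oplus1_{\Z_p}\cdot\cJ_\fm, \]
where $\cJ_\fm$ is spanned by the matrix coefficients $z\mapsto\langle zv,v^*\rangle\in\TT_\fm^\vee$ with $v\in(\rho_\fm\otimes_{\TT_\fm}\TT_\fm^\vee)^{\ab}$ and $v^*\in\rho_\fm^*$.
\end{maincorollary}

\subsubsection{}
Here is the idea of the proof of Theorem \ref{main.hecke}. The Hodge--Tate map sends a class $c\in H^1(Y_1(Np^r)_{\overline\Q},\Z_p(1))$ to a weight two form $f_c$ whose $q$-expansion is a logarithmic derivative. The coefficients $a_{p^k}(f_c)$ are therefore the ghost components of a Witt vector over $\OC$. Its image in $W(\Fpbar)$ controls these coefficients as $k\to\infty$, and hence controls the ordinary part of $f_c$. This yields a surjection $E_p/\fa E\to\TT^{\ord}$.

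For injectivity we must find classes $c$ with prescribed image in $W(\Fpbar)$. To do so we assemble the Witt vectors into a Kirillov model of completed cohomology. We prove that it is faithful using the unbounded denominators theorem of Calegari--Dimitrov--Tang \cite{CDT}, and we compute its image using \'etale $\varphi$-modules.

Theorem \ref{main.lg} is then a computation of the fibers of $E_p/\fa E$. At a scalar point, the dimension of the fiber is one more than the number of generators needed for the algebra $E_p$ near that point. This accounts for the last line of the table.

\begin{remark}
The idea of a Kirillov model for completed cohomology with values in $W(\Cp^\flat)/W(\cO_{\Cp^\flat})$ is due to Colmez--Wang \cite{CW}. They construct it by restriction to a perfectoid disc at a cusp, and they describe its image through the $p$-adic local Langlands correspondence. Their description holds after inverting $p$ at non-Eisenstein maximal ideals, and integrally under a further hypothesis at $p$. The module $D/D^+$ of \S\ref{s.image}, with its mirabolic action, comes from Colmez \cite{Colmez}. We need an integral statement at all maximal ideals, so we give a direct construction. Ordinary conditions on pseudocharacters, related to the quotient $E_p/\fa E$, appear in \cite{WWE,CS}.
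\end{remark}

\subsection{Outline}
In \S\ref{s.prelim} we fix normalizations and establish the basic properties of $E$. In \S\ref{s.witt} we attach Witt vectors to cohomology classes and prove a $q$-expansion principle for them. In \S\ref{s.image} we determine which of these expansions occur. Theorem \ref{main.hecke} is proved in \S\ref{s.ordinary}. Theorem \ref{main.lg} and the two corollaries are proved in \S\ref{s.lg}.

\section{Preliminaries and normalizations}\label{s.prelim}

\subsection{Notation}
We fix embeddings of $\overline\Q$ in $\mathbb C$ and in $\Cp$, and put $\zeta_{p^m}=e^{2\pi i/p^m}$. Let $\epsilon$ be the $p$-adic cyclotomic character. For $z=p^ku$ with $u\in\Z_p^\times$, we write $\sigma_z\in G_p$ for any element that acts on $\Fpbar$ by $x\mapsto x^{p^k}$ and has $\epsilon(\sigma_z)=u^{-1}$. Its image in $G_p^{\ab}$ is well defined. Representations of $G_p^{\ab}$ are viewed as representations of $\Q_p^\times$ through $z\mapsto\sigma_z^{-1}$. Unadorned tensor products are over $\Z_p$.

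\subsection{Modular curves}
\subsubsection{}
For $m\geq1$ put $\Gamma_m=\Gamma_1(N)\cap\Gamma(p^m)$. Let $\Gamma$ be $\Gamma_m$ or $\Gamma_1(Np^m)$; it is a free group. We give the affine curve $Y(\Gamma)$ the $\Q$-structure for which $G_\Q$ acts on modular functions through their Fourier coefficients at $\infty$. Put
\[ H(\Gamma)=H^1(Y(\Gamma)_{\overline\Q},\Z_p(1)),\qquad M(\Gamma)=M_2(\Gamma,\Cp). \]
We identify $f\in M(\Gamma)$ with the differential $f\,dq/q$.

The substitution $\tau\mapsto p^m\tau$ turns level $\Gamma_m$ into level $\Gamma_1(Np^m)\cap\Gamma_0(p^{2m})$. So for $p\nmid n$ the classical Hecke correspondence $T_n^\circ$ acts on both spaces, and $a_{p^k}(T_n^\circ f)=a_{np^k}(f)$ for $k\in\Z$. On the colimits over $m$ of $H(\Gamma_m)$ and $M(\Gamma_m)$, let $\varphi$ be pullback by $\tau\mapsto\tau/p$. Let $t_b$ be pullback by $\tau\mapsto\tau+b$ for $b\in\Z[1/p]$, extended by continuity to $b\in\Q_p$.

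\subsubsection{}
Let $K_m\leq\GL_2(\Z_p)$ be the principal congruence subgroup of level $p^m$, and let $Y_m/\Q$ be the modular curve of level $K_mK_1^{(p)}(N)$. Its geometric components are copies of $Y(\Gamma_m)$ indexed by $(\Z/p^m)^\times$. Thus
\[ H:=\varinjlim_m H^1(Y_{m,\overline\Q},\Z_p(1)) \]
is the group of locally constant families $c=(c_u)_{u\in\Z_p^\times}$ with $c_u\in\varinjlim H(\Gamma_m)$. We say $c$ has level $m$ if it comes from $Y_m$. The space $M$ of weight two forms on this tower has the same description. In these terms the Hecke operators, the Galois group and the mirabolic subgroup of $\GL_2(\Q_p)$ act by
\begin{gather*}
(T_nc)_u=T_n^\circ c_{u/n},\qquad(\sigma c)_u=\sigma(c_{u/\epsilon(\sigma)}),\\
(\gamma_vc)_u=c_{vu},\qquad(\nu_bc)_u=t_{bu}c_u,\qquad(\varphi c)_u=\varphi(c_u),
\end{gather*}
for $v\in\Z_p^\times$ and $b\in\Q_p$. The Hecke and Galois actions commute with each other and with the operators in the second line.

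For $f\in M$ define a function on $\Q_p^\times$ by $a(f,p^ku)=a_{p^k}(f_u)$. Then
\begin{equation}\label{eq.coefficients}
a(T_nf,np^ku)=a_{np^k}(f_u),
\end{equation}
so the functions $a(T_nf,-)$ determine $f$.

Let $H^{(1)}\subseteq H$ and $M^{(1)}\subseteq M$ consist of the families of level $\Gamma_1(Np^r)$ for some $r\geq1$. On $M^{(1)}$ put $\gamma_{p^ku}=U_p^k\gamma_u$ for $k\geq0$. Then $a(\gamma_zf,z')=a(f,zz')$ for $z,z'\in\Z_p\setminus\{0\}$. Let $e=\lim U_p^{n!}$ be the ordinary projector.

\begin{lemma}\label{lem.H}
The module $H$ is $p$-torsion free and $p$-adically separated. The operator $\nu_1-1$ is surjective on $H/p^n$, and its kernel is the image of $H^{(1)}$.
\end{lemma}
\begin{proof}
We have $H(\Gamma)\cong\Hom(\Gamma,\Z_p)$, and $H(\Gamma)/p^n\cong\Hom(\Gamma,\Z/p^n)$ because $\Gamma$ is free. A homomorphism $\Gamma_m\to\Z_p$ that is infinitely $p$-divisible in the colimit extends continuously to an open subgroup of $\SL_2(\Z_p)$. Such a subgroup has finite abelianization, so the homomorphism is zero.

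Since $\Gamma_1(Np^m)/\Gamma_m=\Z/p^m$, the colimit of the Hochschild--Serre spectral sequences reads
\[ H^i\big(\Z_p,\varinjlim H^j(\Gamma_m,\Z/p^n)\big)\Rightarrow\varinjlim H^{i+j}(\Gamma_1(Np^m),\Z/p^n). \]
The group $\Z_p$ has cohomological dimension one, and the abutment vanishes in degree two. So for each $u\in\Z_p^\times$ the operator $t_u-1$ is surjective on $\varinjlim H(\Gamma_m)/p^n$, with kernel the image of $\varinjlim H(\Gamma_1(Np^m))$. A solution $d$ of $(t_u-1)d=c_u$ remains a solution for nearby $u$, and the result for families follows by compactness.
\end{proof}

\subsection{The completed Kirillov model}\label{ss.kirillov}
We use the following facts from \cite[\S\S4--6]{Howe}, where they are deduced from Katz's $q$-expansion principle and the density theorem of Hida and Shimura.
\begin{enumerate}
\item The map $\Kir$ embeds $\VV_{b,\Cp}^{\cusp}$ isometrically in the bounded continuous functions on $\Q_p^\times\times(\Afp)^\times$.
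\item The group $\Q_p^\times$ and the ring of bounded continuous functions on $\Q_p$ act on $\VV_b^{\cusp}$ and its scalar extensions. They commute with $\GL_2(\Afp)$, and act on $\Kir(f)$ by translation and multiplication in the first variable.
\item The module $\VV$ is the $p$-adic completion of the module of cuspidal $f\in M$ with Fourier coefficients in $\Z_p$, and $\Kir(f)(z,n)=a(T_nf,z)$. The submodule $1_{\Z_p}\VV$ is obtained in the same way from $M^{(1)}$, and $U_p^{n!}$ converges pointwise on it to $e$.
\end{enumerate}
We write $e\VV$ for $e(1_{\Z_p}\VV)$. For $f\in W_\lambda$ we have $a(T_nf,z)=\lambda(T_n)a(f,z)$, so $f\mapsto a(f,-)$ is an isometric embedding. This is the embedding meant in Theorem \ref{main.lg}. By (3), $a(f,z)\to0$ as $z\to\infty$.

\subsection{Hecke algebras and the Galois algebra}\label{ss.hecke}
The ring $\TT$ is the inverse limit over $m$ of the $\Z_p$-algebras generated by the $T_n$, $p\nmid n$, on the forms of level $m$ in $M$. By the Eichler--Shimura isomorphism we may use $H$ in place of $M$. Similarly, $\TT^{\ord}$ is the inverse limit of the algebras generated by the $T_n$ and the $\gamma_z$ on the finite level parts of $eM^{(1)}$. Restricting to cusp forms defines a quotient $\TT^{\ord}_{\cusp}$.

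For now, define $E$ as the inverse limit of the algebras generated by $\TT$ and $G_\Q$ on the finite level parts of $H$. Define $E_p$ and $\fa$ as in the introduction.

For $\ell\nmid Np$ put $S_\ell=T_\ell^2-T_{\ell^2}$. With our $\Q$-structure, the congruence relation says that arithmetic Frobenius $\mathrm{Fr}$ at $\ell$ satisfies $\mathrm{Fr}^2-T_\ell\,\mathrm{Fr}+S_\ell=0$ on $H$. (To check the normalization, note that modulo $\ell$ the correspondence $T_\ell^\circ$, acting multiplicatively, sends a modular function $g$ to $\mathrm{Fr}(g)\cdot\mathrm{Fr}^{-1}(\langle\ell\rangle g)^\ell$.) So the cuspidal part of $H\otimes\overline\Q_p$ is $\bigoplus_\pi\rho_\pi^*\otimes M_\pi$. Here $\pi$ runs over the cuspidal representations of weight two and tame level $N$, and $\TT$ and $\GL_2(\Q_p)$ act on the multiplicity spaces $M_\pi$.

The next lemma is an instance of an argument of Scholze \cite{ScholzeLT} and Emerton--Pa\v{s}k\=unas \cite{EP}.

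\begin{lemma}\label{lem.sc}
Let $H^{\mathrm{sc}}$ be the intersection of $H$ with the sum of the $\rho_\pi^*\otimes M_\pi$ for which $\pi_p$ is supercuspidal. Then $E$ acts faithfully on $H^{\mathrm{sc}}$.
\end{lemma}
\begin{proof}
Since $H$ is separated, it suffices to show that $H=H^{\mathrm{sc}}+pH$. Choose $\alpha\in\Mat_2(\mathbb F_p)$ with irreducible characteristic polynomial, and let $\psi(1+p^mx)=\zeta_p^{\tr(\alpha x)}$, a character of $K_m/K_{m+1}$. It defines a rank one $\Z_p[\zeta_p]$-local system on $Y_m$ that is trivial modulo $\zeta_p-1$. As $Y_m$ is affine, every class in $H^1(Y_{m,\overline\Q},\mathbb F_p)$ lifts to this local system. Its pullback to $Y_{m+1}$ is thus the reduction of a $\psi^{\pm1}$-eigenvector in $H\otimes\Z_p[\zeta_p]$.

A principal series contains no such eigenvector. Indeed, an eigenfunction is nonzero at some $g\in\GL_2(\Z_p)$, and its left invariance under the upper unipotent matrices in $K_m$ then forces $g\alpha g^{-1}$ to be upper triangular. The Eisenstein and non-supercuspidal constituents of $H\otimes\overline\Q_p$ are subquotients of principal series. So the eigenvector lies in $H^{\mathrm{sc}}\otimes\Z_p[\zeta_p]$.
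\end{proof}

\subsubsection{}
It follows that $\TT$ acts faithfully on $\VV$. Let $Q_\pi$ be the $\overline\Q_p$-span of $\TT$ in $\End(M_\pi)$, and let $Q=\prod Q_\pi$, the product being over those $\pi$ with $\pi_p$ supercuspidal. The lemma gives embeddings
\[ \TT\subseteq Q,\qquad E\subseteq\Mat_2(Q). \]
By Chebotarev's theorem the trace and determinant send $G_\Q$, and hence $E$, into $\TT$. Thus $E$ is a Cayley--Hamilton algebra of degree two over $\TT$.

There are finitely many mod $p$ eigensystems of tame level $N$. Deformation rings of determinants of the Galois group unramified outside $Np$ are Noetherian \cite[Proposition 3.7]{Chenevier}, and the universal Cayley--Hamilton algebras are finite over them \cite[Proposition 3.6]{WE}. Since $\TT$ is topologically generated by traces, determinants and the finitely many $T_\ell$ with $\ell\mid N$, it is Noetherian, and $E$ is a finite $\TT$-module. In particular all $\TT$-submodules of $E$ are closed, and $G_\Q$ spans $E$. Each $\rho_\pi$ is irreducible, so the trace form on $E$ has no kernel. Hence $E$ is the algebra defined in the introduction.

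For $x\in E$ write $\bar x=\tr(x)-x$.

\begin{lemma}\label{lem.identity}
For $x,y,s\in E$ we have
\begin{equation}\label{eq.identity}
(xy-yx)s=\tr(s)\,xy-\tr(s\bar y)\,x-\tr(xs)\,y+\tr(xs\bar y).
\end{equation}
In particular $\fa E\subseteq E_p$. Moreover, there is a $\delta\in\TT$, not a zero divisor on $E$, such that $\delta E\subseteq E_p$.
\end{lemma}
\begin{proof}
The four terms on the right are $xy(s+\bar s)$, $x(s\bar y+y\bar s)$, $y(xs+\bar s\bar x)$ and $xs\bar y+y\bar s\bar x$. This gives \eqref{eq.identity}, whose right side lies in $E_p$ when $x,y\in E_p$.

Let $I\subseteq\TT$ be generated by the elements $(xy-yx)^2=-\det(xy-yx)$ with $x,y\in E_p$. Then $IE\subseteq\fa E\subseteq E_p$. If $\pi_p$ is supercuspidal, then $\rho_\pi|_{G_p}$ is irreducible by \cite{Saito}. The $\Z$-span of $\rho_\pi^*(G_p)$ is then Zariski dense in $\Mat_2(\overline\Q_p)$, so some element of $I$ is a unit in $Q_\pi$. Hence no nonzero element of $E$ is killed by $I$. Prime avoidance, applied to the associated primes of the finite $\TT$-module $E$, produces $\delta\in I$.
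\end{proof}

\section{Kummer classes and Witt vectors}\label{s.witt}

In this section we attach Witt vectors to cohomology classes, and we show that they detect classes modulo $p$.

\subsection{The Hodge--Tate map at a cusp}
On a smooth rigid curve over $\Cp$, the first derived pushforward of $\hat\cO(1)$ from the pro-\'etale site to the \'etale site is naturally $\Omega^1$, and the Kummer class of a unit $g$ corresponds to $dg/g$ \cite[Proposition 3.23 and Lemma 3.24]{ScholzeSurvey}. We obtain a $\Z_p$-linear map $\HT$ from $H(\Gamma)$ to the analytic differentials on $Y(\Gamma)_{\Cp}$. It commutes with $G_p$ and with pullback and trace along finite \'etale maps. Its description by logarithmic derivatives goes back to Coleman \cite{Coleman}.

Let $t$ be the parameter at $\infty$, so $t=q^{1/p^m}$ for $\Gamma_m$ and $t=q$ for $\Gamma_1(Np^m)$. Put $\cU=1+t\OC[[t]]$. This is the additive group of big Witt vectors, so
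\begin{equation}\label{eq.bigwitt}
\cU\cong\prod_{p\nmid n}W(\OC).
\end{equation}
The ghost components of the $n$th factor of $U\in\cU$ are the coefficients of $t^{np^k}$, $k\geq0$, in $tU'/U$. In particular $\cU$ is $p$-adically complete.

\begin{proposition}\label{prop.HT}
Let $c\in H(\Gamma)$. There are unique $r_c\in\Z_p$ and $U_c\in\cU$ such that the pullback of $c$ to the punctured disc $0<|t|<1$ is the Kummer class of $t^{r_c}U_c$. We have $\HT(c)=f_c\,dq/q$ with $f_c\in M(\Gamma)$, and
\[ f_c\,\frac{dq}q=r_c\frac{dt}t+\frac{dU_c}{U_c}. \]
The forms $f_c$ span $M(\Gamma)$ over $\Cp$.
\end{proposition}
\begin{proof}
The class of $c$ modulo $p^n$ is represented by a rational function $g$ whose divisor on $Y(\Gamma)$ is divisible by $p^n$. The Tate curve maps the open unit disc to the compactified modular curve. This map has finite fibers, because $1/j$ is a coordinate on the disc $|q|<1$. So $g(t)$ has finitely many zeros and poles on the disc, and
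\begin{equation}\label{eq.factor}
g(t)=t^{r}R(t)^{p^n}U(t),
\end{equation}
with $R$ rational, $U$ analytic and nowhere zero, and $U(0)=1$. The Newton polygon shows that $U\in\cU$. The pair $(r,U)$ is determined modulo $p^n$ by the pullback of $c$. Passing to the limit gives $(r_c,U_c)$, and with it the formula for $\HT(c)$ on the disc.

The same argument applies at every cusp. So $\HT(c)$ has logarithmic poles, with the same residues as $c$, and it is algebraic by GAGA. Classes from the compactified curve span the cusp forms by the Hodge--Tate decomposition. Every system of residues with sum zero occurs, so the $f_c$ span $M(\Gamma)$.
\end{proof}

Applying this to each component gives a $\TT$-linear map $H\to M$, $c\mapsto f_c$. If $c\in H$ has level $m$, let $w_m(c)\in W(\OC)$ be the first factor of $U_{c_1}$ in \eqref{eq.bigwitt}. It is determined by its ghost components, which are
\begin{equation}\label{eq.ghost}
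\mathrm{gh}_k(w_m(c))=p^m\,a(f_c,p^{k-m}),\qquad k\geq0.
\end{equation}
For $c\in H^{(1)}$, the parameter $t=q$ gives in the same way a vector $w_0(c)$, which satisfies \eqref{eq.ghost} with $m=0$.

\subsection{A Kirillov functional}
Put $A=W(\Cp^\flat)$ and $A^+=W(\cO_{\Cp^\flat})$, with Frobenius $\varphi$. Put $\zeta^\flat=(1,\zeta_p,\zeta_{p^2},\dots)$, $\mu=[\zeta^\flat]-1$ and $\mu_r=\varphi^{-r}(\mu)$. There is a ring homomorphism $\theta_\infty:A^+\to W(\OC)$ with ghost components $\theta\circ\varphi^k$, where $\theta$ is Fontaine's map. It induces isomorphisms $A^+/(\mu/\mu_r)\cong W_r(\OC)$ \cite[\S3]{BMS}.

Fix $n\geq1$, and write $A_n=A/p^n$ and $A_n^+=A^+/p^n$. Then $A_n=A_n^+[1/\mu]$. Put
\[ B_n=A_n/A_n^+,\qquad\hat B_n=\varprojlim_r A_n/\mu_r^{-1}A_n^+. \]
Both carry actions of $A^+$, $\varphi^{\pm1}$ and $G_p$. The map $B_n\to\hat B_n$ is injective: for $n=1$ this is seen from valuations, and the general case follows by induction since $A/A^+$ is $p$-torsion free. Also $\mu\hat B_n\subseteq B_n$, because $\mu$ kills any element whose component at $r=0$ vanishes.

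Division by $\mu$ embeds $W_r(\OC)/p^n=A_n^+/(\mu/\mu_r)$ in $A_n/\mu_r^{-1}A_n^+$. As the $W_r(\OC)$ are $p$-torsion free, we get in the limit an $A^+$-linear injection
\[ \iota:W(\OC)/p^n\hookrightarrow\hat B_n. \]
Ghost components show that the Verschiebung $V$ corresponds to $x\mapsto(\mu/\mu_1)\varphi^{-1}(x)$, so $\iota V=\varphi^{-1}\iota$. For $\sigma\in G_p$ we have $\sigma(\mu)/\mu\equiv\epsilon(\sigma)$ modulo $\mu$, so $\iota\sigma=\epsilon(\sigma)\,\sigma\iota$.

\begin{proposition}\label{prop.kappa}
The formula $\kappa(c)=\varphi^m\iota(w_m(c))$ is independent of $m$ and defines a homomorphism $\kappa:H/p^n\to B_n$. For $b\in\Q_p$ and $\sigma\in G_p$,
\begin{equation}\label{eq.equivariance}
\kappa(\varphi c)=\varphi\kappa(c),\qquad\kappa(\nu_bc)=[\zeta^\flat]^b\kappa(c),\qquad\kappa(\sigma\gamma_{\epsilon(\sigma)}c)=\epsilon(\sigma)\,\sigma\kappa(c).
\end{equation}
\end{proposition}
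\begin{proof}
By \eqref{eq.ghost} we have $w_{m+1}(c)=Vw_m(c)$, also for $m=0$ when $c\in H^{(1)}$. So $\kappa$ is well defined with values in $\hat B_n$.

The pullback of $f(q)\,dq/q$ by $\tau\mapsto\tau/p$ is $p^{-1}f(q^{1/p})\,dq/q$, so $w_{m+1}(\varphi c)=w_m(c)$. This gives the first identity. For $b\in\Z_p$, the operator $\nu_b$ multiplies the $k$th ghost component of $w_m(c)$ by $\zeta_{p^m}^{bp^k}$. It therefore multiplies $w_m(c)$ by $\theta_\infty([\zeta^\flat]^{b/p^m})$. This gives the second identity for $b\in\Z_p$, and the relation $\varphi\nu_b\varphi^{-1}=\nu_{pb}$ gives it in general. The third follows from $w_m(\sigma\gamma_{\epsilon(\sigma)}c)=\sigma w_m(c)$.

Finally, $\nu_1-1$ is surjective by Lemma \ref{lem.H}, so $\kappa$ takes values in $\mu\hat B_n\subseteq B_n$.
\end{proof}

\subsection{A $q$-expansion principle}
We use the unbounded denominators theorem \cite[Theorem 1.0.1 and the remark following it]{CDT} in the following form. \emph{A holomorphic modular form of integral weight on a finite index subgroup of $\SL_2(\Z)$, whose Fourier coefficients at $\infty$ are integers in a number field, is modular for a congruence subgroup.}

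\begin{proposition}\label{prop.qexp}
If $c\in H/p$ satisfies $\kappa(xc)=0$ for all $x\in E$, then $c=0$.
\end{proposition}
\begin{proof}
Lift $c$ to a class of level $m$ in $H$, fix $v\in\Z_p^\times$, and put $c'=c_v\in H(\Gamma_m)$. The last identity in \eqref{eq.equivariance} shows that $\kappa(\gamma_uT_n\sigma c)=0$ in $B_1$ for all $u\in\Z_p^\times$, $p\nmid n$ and $\sigma\in G_\Q$. For $u=n\epsilon(\sigma)v$, the component at $1$ of this class is $T_n^\circ\sigma c'$. Its Witt vector $w_m$ is the $n$th factor of $U_{\sigma c'}$, as one sees on ghost components. Since $\iota$ is injective, $U_{\sigma c'}$ is a $p$th power in $\cU$ for every $\sigma\in G_\Q$. After replacing $m$ by $m+1$, we also have $p\mid r_{\sigma c'}$.

Represent $c'$ modulo $p$ by a modular function $g$ with coefficients in a number field $L$ and leading coefficient $1$. Then $h=g^{1/p}\in L((t))$ is a meromorphic function on the upper half plane, on which $\Gamma_m$ acts through the character $c'$ modulo $p$. We claim that at every finite place of $L$, the series $h$ is meromorphic on the open unit disc. The factorization \eqref{eq.factor} is available at every such place, so it suffices to know that its factor $U$ is a $p$th power. Above $p$ this is what we have just shown. At the other places it follows from the binomial series.

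Choose a nonzero $P\in\Z[x]$ such that $P(j)^pg$ is integral over $\Z[j]$. Then $P(j)h$ is also integral over $\Z[j]$. For large $k$, the function $h_1=\Delta^kP(j)h$ thus satisfies a monic equation whose coefficients are holomorphic modular forms of level one with integral $q$-expansions. So $h_1$ is a holomorphic modular form on the kernel of $c'$ modulo $p$. At each finite place, $h_1$ is meromorphic on the open unit disc and integral over $\Z[[q]]$. It is therefore analytic and bounded by $1$ there. Thus its coefficients are algebraic integers, and \cite{CDT} shows that the kernel of $c'$ modulo $p$ is a congruence subgroup.

So $c'$ modulo $p$ extends to the closure of $\Gamma_m$ in $\SL_2(\hat\Z)$. For $\ell\neq p$, the $\ell$-component of this closure is generated by pro-$\ell$ subgroups, so the character is trivial on it. Hence $c'$ modulo $p$ vanishes on $\Gamma_{m'}$ for some $m'$.
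\end{proof}

\section{The image of the Kirillov map}\label{s.image}

In this section we combine the functionals $c\mapsto\kappa(xc)$, $x\in E$, into one map and compute its image.

\subsection{Two lemmas on $\varphi$-modules}
Let $G_\infty$ be the kernel of $\epsilon$ on $G_p$. It is the absolute Galois group of $K^\flat\subseteq\Cp^\flat$, the completed perfection of $\mathbb F_p((\zeta^\flat-1))$. Put $A_0=W(K^\flat)$ and $A_0^+=W(\cO_{K^\flat})$. For a discrete $p$-power torsion $G_\infty$-module $X$, put
\[ D(X)=(X\otimes A)^{G_\infty},\qquad D^+(X)=(X\otimes A^+)^{G_\infty}. \]
By \cite[\S A1.2]{Fontaine} and the Ax--Sen--Tate theorem, $D$ is an exact equivalence from the finite modules $X$ to the finite length $A_0$-modules with a bijective semilinear $\varphi$. A general $X$ is the union of its finite submodules.

\begin{lemma}\label{lem.trace}
Let $X$ be finite and killed by $p^n$. If $x\in(X\otimes A/A^+)^{G_\infty}$, then $\mu^nx\in D(X)/D^+(X)$.
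\end{lemma}
\begin{proof}
The algebraic closure of $K^\flat$ is dense in $\Cp^\flat$. So there is a finite Galois extension $L/K^\flat$, splitting $X$, such that $x$ has a lift $\tilde x\in X\otimes W(L)$. Choose $\beta\in\cO_L$ with nonzero trace. Since $L$ is perfect, we may replace $\beta$ by a $p$-power root and assume that its trace divides $\zeta^\flat-1$. Put $s=\sum_g g[\beta]\in A_0^+$, the sum being over $\Gal(L/K^\flat)$. Then $\mu\in(s,p)$, so $\mu^n\in(s,p^n)$. The element $\sum_gg([\beta]\tilde x)$ lies in $D(X)$ and lifts $sx$.
\end{proof}

\begin{lemma}\label{lem.submodule}
Let $P\subseteq D(X)$ be an $A_0^+$-submodule with $\varphi(P)=P$. There is a $G_\infty$-submodule $X'\subseteq X$ such that
\[ D(X')\subseteq P\subseteq X'\otimes A+X\otimes A^+. \]
\end{lemma}
\begin{proof}
The largest $A_0$-submodule of $P$ is stable under $\varphi^{\pm1}$, so it equals $D(X')$ for some $X'$. Passing to $X/X'$, we may assume that $P$ contains no nonzero $A_0$-submodule. We must then show $P\subseteq X\otimes A^+$, and for this we may assume $X$ is finite.

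Call a subset of $D(X)$ bounded if it lies in a finitely generated $A_0^+$-submodule. The module $P[p]$ is an $\cO_{K^\flat}$-submodule of a finite-dimensional $K^\flat$-vector space, and it contains no line. Its gauge function is therefore a norm on its span. All such norms are equivalent because $K^\flat$ is complete, so $P[p]$ is bounded.

Suppose $P[p^i]$ is bounded. Choose a finitely generated submodule $P'\subseteq P[p^{i+1}]$ such that $p^iP'$ and $p^iP[p^{i+1}]$ have the same $K^\flat$-span. The latter is contained in $P[p]$, so is bounded. Hence $\mu^aP[p^{i+1}]\subseteq P'+P[p^i]$ for some $a$. By induction, $P$ is bounded.

Write $X\otimes A\cong\bigoplus_i W_{n_i}(\Cp^\flat)$, using a decomposition of $X$ into cyclic groups. The Witt coordinates of the elements of $P$ are bounded, and $\varphi$ raises them to the $p$th power. Since $\varphi(P)\subseteq P$, they lie in $\cO_{\Cp^\flat}$.
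\end{proof}

\subsection{The image}
From now on let $X=E^\vee$, with $G_p$ acting by $(\sigma l)(x)=l(\sigma^{-1}x)$. Put $\mathbf H=H\otimes\Q_p/\Z_p$. For a torsion-free $\Z_p$-module $B$, we identify $X\otimes B$ with the continuous homomorphisms from $E$ to the discrete group $B\otimes\Q_p/\Z_p$. The maps $\kappa$ for varying $n$ are compatible, so they define
\[ \cK:\mathbf H\to X\otimes A/A^+,\qquad\cK(c)(x)=\kappa(xc). \]

\begin{proposition}\label{prop.image}
The map $\cK$ is injective, with image $D(X)/D^+(X)$.
\end{proposition}
\begin{proof}
Injectivity can be checked on the $p$-torsion, where it is Proposition \ref{prop.qexp}. By \eqref{eq.equivariance}, the image is fixed by $G_\infty$, and $\cK$ intertwines $\varphi$ with $\varphi$ and $\nu_b$ with $[\zeta^\flat]^b$. Since $(\nu_1-1)^n$ is surjective on $\mathbf H[p^n]$, Lemma \ref{lem.trace} shows that the image lies in $D(X)/D^+(X)$.

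Let $P\subseteq D(X)$ be the preimage of $\cK(\mathbf H)$. Then $\varphi(P)=P$. The elements $[\zeta^\flat]^b$ span each quotient $A_0^+/(p^n,\mu^a)$, and every element of $X\otimes A/A^+$ is killed by some ideal $(p^n,\mu^a)$. So $P$ is an $A_0^+$-module. Let $X'$ be given by Lemma \ref{lem.submodule}. It remains to show that $X'=X$.

The orthogonal complement of $X'$ in $E$ is contained in
\[ Z=\{y\in E:\kappa(y\mathbf H)=0\}. \]
This is a $\TT$-submodule of $E$. It is stable under left multiplication by $G_p$, by \eqref{eq.equivariance} and because the $\gamma_u$ commute with $E$. If $y\in Z$, Lemma \ref{lem.identity} gives $E\delta y\subseteq E_py\subseteq Z$. This says that $\cK(\delta yc)=0$ for all $c$, so $\delta y$ kills $\mathbf H$. Since $H$ is separated, $\delta y=0$, and therefore $y=0$.
\end{proof}

\section{The ordinary Hecke algebra}\label{s.ordinary}

In this section we prove Theorem \ref{main.hecke}.

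\subsection{Ordinary projection}
For $c\in H^{(1)}$, let $\bar w(c)\in W(\Fpbar)$ be the reduction of $w_0(c)$. We regard $W(\Fpbar)$ as a subring of both $\OC$ and $A^+$. The restriction of $\theta_\infty$ to it is a section of the reduction map $W(\OC)\to W(\Fpbar)$. For $\sigma\in G_p$ we have
\begin{equation}\label{eq.wbar}
\bar w(\sigma c)=\sigma\,\bar w(\gamma_{\epsilon(\sigma)}^{-1}c).
\end{equation}
The right side depends only on the image of $\sigma$ in $G_p^{\ab}$. Hence $\bar w(\fa H^{(1)})=0$.

\begin{lemma}\label{lem.tail}
For $c\in H^{(1)}$ and $z\in\Z_p\setminus\{0\}$, we have $a(ef_c,z)=\bar w(\sigma_zc)$.
\end{lemma}
\begin{proof}
If the coordinates $x_i$ of a Witt vector all lie in the maximal ideal of $\OC$, then its ghost components $\sum_{i\leq k}p^ix_i^{p^{k-i}}$ tend to zero. Applying this to $w_0(c)-\theta_\infty(\bar w(c))$ gives
\[ a(f_c,p^k)-\varphi^k\bar w(c)\to0\qquad(k\to\infty). \]
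The maps $\varphi^{n!}$ converge pointwise to the identity on $W(\Fpbar)$. So for $z=p^ku$,
\[ a(ef_c,z)=\lim_na(f_{\gamma_uc},p^{n!+k})=\varphi^k\bar w(\gamma_uc). \]
By \eqref{eq.wbar}, this is $\bar w(\sigma_zc)$.
\end{proof}

\subsection{Proof of Theorem \ref{main.hecke}}
We saw in Lemma \ref{lem.identity} that $\fa E\subseteq E_p$. Lemma \ref{lem.tail}, applied to all the classes $T_nc$, gives
\[ ef_{\sigma_zc}=\gamma_z\,ef_c\qquad(z\in\Z_p\setminus\{0\}). \]
These elements $\sigma_z$ are dense in $G_p$. At each finite level the forms $ef_c$ span the ordinary forms, by Proposition \ref{prop.HT}. So $\sigma_z\mapsto\gamma_z$ extends to a continuous surjection from $E_p$ to the ordinary Hecke algebra of each finite level. By compactness we get a surjection $E_p\to\TT^{\ord}$. Its kernel consists of those $x$ with $ef_{xc}=0$ for all $c\in H^{(1)}$. It contains $\fa E$, by Lemma \ref{lem.tail} and because $\bar w(\fa H^{(1)})=0$.

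Conversely, let $x$ be in the kernel. Then $\bar w(xc)=0$ for all $c\in H^{(1)}$. The group $G_p$ acts on $X^{\ab}=(E/\fa E)^\vee\subseteq X$ through $G_p^{\ab}$. So $G_\infty$ acts on it through $\Gal(\Fpbar/\mathbb F_p)$. By Hilbert's Theorem 90, $X^{\ab}\otimes W(\Fpbar)$ is spanned over $W(\Fpbar)$ by its $G_\infty$-invariants.

Let $d$ be such an invariant, killed by $p^n$, say. Then $\mu^{-1}d\in D(X)$. By Proposition \ref{prop.image} there is a unique $\bar c\in\mathbf H$ with $\cK(\bar c)=\mu^{-1}d$. Since $\cK$ is injective, $\bar c$ is killed by $p^n$ and by $\nu_1-1$. By Lemma \ref{lem.H}, $\bar c=c\otimes p^{-n}$ for some $c\in H^{(1)}$.

Write $d(x)=d'\otimes p^{-n}$ with $d'\in W(\Fpbar)$. Evaluating $\cK(\bar c)=\mu^{-1}d$ at $x$ gives $\iota(w_0(xc))=\iota(\theta_\infty(d'))$ in $B_n$. As $\iota$ is injective, we obtain
\[ d'\equiv\bar w(xc)=0\pmod{p^n}. \]
Thus $d(x)=0$ for every $d$. Hence $x$ is orthogonal to $X^{\ab}$, that is, $x\in\fa E$. \qed

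\section{Local-global compatibility}\label{s.lg}

In this section we pass from Hecke algebras to eigenspaces by duality. We then compute the fibers of $E_p/\fa E$.

\subsection{Duality}
For $f\in\VV\otimes\Q_p/\Z_p$, define $\Phi_f:\Q_p^\times\to\TT^\vee$ by $\Phi_f(z)(T)=a(Tf,z)$. By \eqref{eq.coefficients}, the map $f\mapsto\Phi_f$ is injective.

\begin{lemma}\label{lem.duality}
The image of $\Phi$ is the direct sum of $C_c(\Q_p^\times,\TT^\vee)$ and the space of functions
\[ z\mapsto1_{\Z_p}(z)\cdot\big(T\mapsto l(T\gamma_z)\big),\qquad l\in(\TT^{\ord}_{\cusp})^\vee. \]
For every continuous $\lambda:\TT\to F$,
\[ W_\lambda=\cS(\Q_p^\times,F)\oplus1_{\Z_p}\cdot\big\{z\mapsto l(\gamma_z)\ :\ l\in(\TT^{\ord}_{\cusp}\otimes_{\TT,\lambda}F)^*\big\}. \]
\end{lemma}
\begin{proof}
With any of these coefficients, write
\[ f=(1-1_{\Z_p})f+(1-e)1_{\Z_p}f+e1_{\Z_p}f. \]
The Kirillov functions of the first two terms tend to zero at $0$ and $\infty$. A nonzero ordinary element does not have this property, since it is the limit of its images under $U_p^{n!}$.

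If $T\in\TT$ is orthogonal to all the values $\Phi_f(1)$, then $Tf=0$ for all $f$, as we see by applying translations and Hecke operators to $f$. So $T=0$, and these values fill out $\TT^\vee$. Multiplying by indicator functions and translating gives all of $C_c(\Q_p^\times,\TT^\vee)$.

At finite level, $(h,f)\mapsto a(hf,1)$ is a perfect pairing between the lattice of ordinary cusp forms and its Hecke algebra. Indeed, by \eqref{eq.coefficients} every Fourier coefficient of every $f_u$ has the form $a(hf,1)$. In the limit we get $e\VV\otimes\Q_p/\Z_p=(\TT^{\ord}_{\cusp})^\vee$. This proves the first assertion.

Now take $p^n$-torsion, extend scalars and complete. We find that $1_{\Z_p^\times}\VV\hat\otimes F$ is the space of continuous maps $\Z_p^\times\to\Hom_{\cts}(\TT,F)$, and that $e\VV\hat\otimes F=\Hom_{\cts}(\TT^{\ord}_{\cusp},F)$. The first fact gives $\cS(\Q_p^\times,F)\subseteq W_\lambda$, because $W_\lambda$ is closed and stable under translation. The second describes the ordinary part of $W_\lambda$. Continuity of $l$ is automatic, since $\TT^{\ord}_{\cusp}$ is finite over $\TT$ by Theorem \ref{main.hecke}.
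\end{proof}

\subsection{Localization}\label{ss.local}
Suppose now that $\rho=\rho_\lambda$ is irreducible. If $F=\Fpbar$, let $R$ be the localization of $\TT$ at $\ker\lambda$. If $F=\Cp$, let $R$ be the strict henselization of this localization. Then $R$ is a henselian local ring, flat over $\TT$. We write $\fm_R$ for its maximal ideal and $k_R\subseteq F$ for its residue field. The field $k_R$ is finite or algebraically closed, so $\rho$ is defined over it.

A Cayley--Hamilton algebra over a henselian local ring is a matrix algebra if its residual determinant is split and absolutely irreducible \cite[Theorem 2.22]{Chenevier}. Thus
\[ E_R:=E\otimes_\TT R=\End_R(V),\qquad V=R^2,\qquad V\otimes_RF=\rho^*. \]
Put $\cO=E_p\otimes_\TT R\subseteq E_R$.

\begin{lemma}\label{lem.cusp}
We have $\TT^{\ord}_{\cusp}\otimes_\TT R=\cO/\fa E_R$.
\end{lemma}
\begin{proof}
The image of $E$ in $\Mat_2(k_R)$ is everything if $F=\Fpbar$, and is Zariski dense if $F=\Cp$. So there are $x,y\in E$ such that $T=(xy-yx)^2\in\TT$ is a unit in $R$. The cusps are defined over cyclotomic fields, so $E$ acts through a commutative quotient on the residues of classes in $H$. By Proposition \ref{prop.HT}, $T$ therefore maps $M$ into the cusp forms. So $T$ kills the kernel of $\TT^{\ord}\to\TT^{\ord}_{\cusp}$. Now apply Theorem \ref{main.hecke} and flatness.
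\end{proof}

\begin{proof}[Proof of Corollary \ref{main.families}]
Take $R=\TT_\fm$, so that $V=\rho_\fm^*$. By Lemma \ref{lem.cusp}, the elements of $(\TT^{\ord}_{\cusp,\fm})^\vee$ are the restrictions to $\cO$ of the elements of $(E_R/\fa E_R)^\vee$. As a left module $E_R$ is $V\oplus V$, and $V^\vee=\rho_\fm\otimes_R R^\vee$. So these functionals are the sums of the maps $x\mapsto\langle v,xv^*\rangle(1)$ with $v\in(\rho_\fm\otimes_RR^\vee)^{\ab}$ and $v^*\in V$. Since $\langle v,\sigma_zv^*\rangle=\langle zv,v^*\rangle$, Lemma \ref{lem.duality} gives the result.
\end{proof}

By Lemmas \ref{lem.duality} and \ref{lem.cusp}, Theorem \ref{main.lg} is now a statement about the algebra
\[ \mathcal B=\cO/(\fa E_R+\fm_R\cO). \]
We must show that the functions $z\mapsto l(\sigma_z)$, for $k_R$-linear maps $l:\mathcal B\to F$, make up $\cJ(\rho_p)$.

\subsection{The non-scalar case}
Since $E_R\cong V\oplus V$, the commutative ring $\cO/\fa E_R$ acts faithfully on $V/\fa V$. The reduction of this module modulo $\fm_R$ becomes $(\rho_p^{\ab})^*$ over $F$.

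Suppose $\rho_p$ is not scalar. Then this reduction either has dimension at most one, or is a plane on which some element acts by a non-scalar matrix. In both cases it is cyclic. By Nakayama's lemma $V/\fa V$ is cyclic, and being faithful it is isomorphic to $\cO/\fa E_R$. So $\mathcal B\otimes_{k_R}F$ acts faithfully on $(\rho_p^{\ab})^*$. The functions $l(\sigma_z)$ are therefore the matrix coefficients of $\sigma_z$ on $(\rho_p^{\ab})^*$. These are the matrix coefficients of $z$ on $\rho_p^{\ab}$, as required.

\subsection{The scalar case}\label{ss.scalar}
Suppose $\rho_p=\chi\oplus\chi$. Put $\fr=\cO\cap\fm_RE_R$, so that $\cO=R+\fr$. Commutators in $\cO$ are then commutators of elements of $\fr$. For $x,y\in\fr$ and $s\in E_R$, the identity \eqref{eq.identity} gives
\[ (xy-yx)s\equiv\tr(s)\,xy\pmod{\fm_R\cO}. \]
Since $E_R$ has elements of trace one, it follows that $\fa E_R+\fm_R\cO=\fr^2+\fm_R\cO$. Thus
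\[ \mathcal B=k_R\oplus\fn,\qquad\fn=\fr/(\fr^2+\fm_R\cO),\qquad\fn^2=0. \]
The image of $\sigma_z$ in $\mathcal B$ is $\chi(z)(1+\eta(z))$ for a homomorphism $\eta:\Q_p^\times\to\fn$ whose values span $\fn$. So our space of functions is $F\chi\oplus\chi\cdot\mathfrak t$, for a subspace $\mathfrak t\subseteq\Hom_{\cts}(\Q_p^\times,F)$ of dimension $\dim\fn$.

By Cayley--Hamilton, every element of $\fr/\fm_R\cO$ has square zero. So this ideal of the finite-dimensional algebra $\cO/\fm_R\cO$ is nilpotent. By Nakayama's lemma, lifts of a basis of $\fn$ generate $\cO$ as an $R$-algebra. On the other hand $\cO$ contains $\delta E_R$, and $\delta$ is not a zero divisor in $R$. So $\cO$ is not commutative, and $\dim\fn\geq2$.

The space $\Hom_{\cts}(\Q_p^\times,F)$ has dimension two unless $F=\overline{\mathbb F}_2$, when it has dimension three. The following lemma therefore completes the proof of Theorem \ref{main.lg}.

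\begin{lemma}
If $F=\overline{\mathbb F}_2$, then $\dim\fn=3$.
\end{lemma}
\begin{proof}
We first choose a quotient of $\cO$. The constant families in $1_{\Z_2}\VV$ are Katz's cuspidal $2$-adic modular forms. The Hecke algebra $\mathbf h$ of their ordinary part is Hida's ordinary Hecke algebra. It is finite over $\Z_2[[\Z_2^\times]]$, acting through the weight two diamond operators $\langle u\rangle$ at $2$ (see \cite[\S6.4]{Howe}). It is also free over this local ring. Indeed, for $N\geq5$ the Igusa tower is a $\Z_2^\times$-torsor over the affine ordinary locus of $X_1(N)$. So Katz's cusp forms modulo $2$ form an injective smooth representation of $\Z_2^\times$. The algebra $\mathbf h$ is $2$-torsion free, and $\mathbf h/2$ is dual to a direct summand of this representation.

We already know that $1_{\Z_2}\chi\in W_\lambda$, and $\chi$ is trivial on the pro-$2$ group $\Z_2^\times$. Hence $\mathbf h\otimes_\TT R\neq0$. Put
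\[ \II=(\mathbf h\otimes_\TT R)/(\langle-1\rangle+1). \]
This is a quotient of $\cO$, so it is local with residue field $k_R$. It is nonzero and finite free over $\Z_2[[1+4\Z_2]]$, so it has dimension two.

Let $\xi:\cO\to\II$ be the quotient map, and put $\xi'(x)=\xi(\bar x)$. Both are algebra homomorphisms, and in $\II$ we have $\tr=\xi+\xi'$ and $\det=\xi\xi'$. The character $\psi=\xi/\xi'$ of $G_2$ is residually trivial. For $u\in\Z_2^\times$ we have $\xi(\sigma_u)=1$. On constant families $S_\ell$ is $\ell$ times the diamond operator of $\ell$, so $\psi(\sigma_u)=\det(\sigma_u)^{-1}=u\langle u\rangle$. By Tate duality,
\[ H^2(G_2,\II(\psi))\cong\II/J,\qquad J=(\psi(g)-\epsilon(g):g\in G_2). \]
The proper ideal $J$ contains $\langle u\rangle-u^{-2}$ for all $u$. In particular it contains $2$ and $\langle5\rangle-5^{-2}$, so $\II/J$ is finite. By Krull's principal ideal theorem, $J$ is not principal.

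Now suppose that $\dim\fn=2$, so that $\cO$ is generated by two elements $x,y$. By Cayley--Hamilton it is spanned by $1,x,y,xy$. These four elements span $\Mat_2(R[1/\delta])$, so they are a basis of $\cO$. The multiplication table depends only on $\tr\,x$, $\tr\,y$, $\tr\,xy$, $\det x$ and $\det y$. Hence, for any $\beta,\beta'\in\II$, the assignment
\[ x\mapsto\begin{bmatrix}\xi(x)&\beta\\0&\xi'(x)\end{bmatrix},\qquad y\mapsto\begin{bmatrix}\xi(y)&\beta'\\0&\xi'(y)\end{bmatrix} \]
defines an $R$-algebra homomorphism on $\cO$. Its restriction to $G_2$ is continuous and gives a class in $H^1(G_2,\II(\psi))$. Since $G_2$ spans $\cO$, the classes for $(\beta,\beta')=(1,0)$ and $(0,1)$ have linearly independent images in $\Hom(G_2,k_R)$.

The cohomology of $G_2$ with coefficients in $\II(\psi)$ is computed by a perfect complex, compatibly with base change \cite[Chapters 3--4]{Nekovar}. The groups $H^i(G_2,k_R)$ have dimensions $1,3,1$, so a minimal such complex has the form $\II\to\II^3\xrightarrow{\partial}\II$. Our two classes give elements of $\ker\partial$ that are part of a basis of $\II^3$. So the image of $\partial$, which is $J$, is principal. This is a contradiction.
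\end{proof}

\subsection{Proof of Corollary \ref{main.howe}}
Write $W$ for the space of homomorphisms in the statement. No nonzero Kirillov function is fixed by the full unipotent subgroup at a prime $\ell\neq p$, so every local factor of $\pi^{(p)}$ is infinite-dimensional. By the theory of new vectors, for some $N\geq5$ there is a nonzero $K_1^{(p)}(N)$-fixed vector $v\in\pi^{(p)}$ that is an eigenvector of all the $T_n$. Since $\pi^{(p)}$ embeds in $\VV_{b,\Cp}^{\cusp}$, the eigenvalues define a continuous $\lambda:\TT\to\Cp$. Evaluation at $v$ embeds $W$ in $W_\lambda$. By uniqueness of Whittaker functionals, the resulting map to functions on $\Q_p^\times$ agrees up to a scalar with that of \cite[\S7.2]{Howe}.

We claim that $W=W_\lambda$. The space $W$ is nonzero and stable under translation and under multiplication by bounded continuous functions on $\Q_p$. So it contains $C_c(\Q_p^\times,\Cp)$. Let $f\in W_\lambda$, and let $\alpha\in\Cp[\GL_2(\Afp)]$ kill $v$. For every $h\in C_c(\Q_p^\times,\Cp)$ we have $hf\in W$, so $h\cdot\alpha f=\alpha(hf)=0$. Since $\Kir$ is injective, $\alpha f=0$. Thus $v\mapsto f$ extends to an element of $W$. This proves the claim, and the general formula now follows from Theorem \ref{main.lg}.

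The Galois representation of a classical cusp form is irreducible. If $k\geq2$, its Hodge--Tate weights are distinct, so $\rho_p$ falls under the first three lines of the table. For those lines the formula is \eqref{eq.howe}. If $k=1$, then $\rho_p$ has finite image, so the fourth line does not occur. The last line gives (2). \qed

\begin{example}
The weight one form $\eta(\tau)\eta(23\tau)$ has trivial Galois representation at $p=59=6^2+23$. So $W_\pi/\cS(\Q_p^\times,\Cp)$ has dimension three. The completion of the smooth Kirillov model of $\pi_p$ accounts only for $1_{\Z_p}$ and $1_{\Z_p}v_p$.
\end{example}

\begin{example}\label{ex.eisenstein}
Theorem \ref{main.lg} fails for reducible $\rho$. Consider the weight four Eisenstein series
\[ G=\frac1{240}\prod_{\ell\mid Np}(1-\ell^3)+\sum_{n\geq1}\ \sum_{d\mid n,\ (d,Np)=1}d^3q^n. \]
The function $1_{\Z_p^\times}\cdot G$ is cuspidal, so $G$ defines an eigensystem $\lambda:\TT\to\Cp$, with $\rho_\lambda=1\oplus\epsilon^{-3}$. If $1_{\Z_p}$ belonged to $W_\lambda$, the corresponding cusp form $f$ would differ from $G$ by a nonzero constant. For $\ell\nmid Np$ the operator $T_\ell$ acts on $G-f$ by $1+\ell^3$, whereas it acts on constants by $1+\ell^{-1}$. So $1_{\Z_p}\notin W_\lambda$, although the trivial character is a subrepresentation of $\rho_\lambda|_{G_p}$.
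\end{example}

\begin{thebibliography}{99}

\bibitem{AM} R.~Adibhatla and J.~Manoharmayum, \emph{Higher congruence companion forms}, arXiv:1007.0181.

\bibitem{BD} A.~Betina and M.~Dimitrov, \emph{Geometry of the eigencurve at CM points and trivial zeros of Katz $p$-adic $L$-functions}, Adv. Math. \textbf{384} (2021).

\bibitem{BMP} A.~Betina, A.~Maksoud and A.~Pozzi, \emph{The eigencurve at crystalline points with scalar Frobenius and Gross--Stark regulators}, arXiv:2502.00876.

\bibitem{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{128} (2018).

\bibitem{BE} C.~Breuil and M.~Emerton, \emph{Repr\'esentations $p$-adiques ordinaires de $\GL_2(\Q_p)$ et compatibilit\'e local-global}, Ast\'erisque \textbf{331} (2010).

\bibitem{CDT} F.~Calegari, V.~Dimitrov and Y.~Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. \textbf{38} (2025); arXiv:2109.09040.

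\bibitem{CS} F.~Calegari and J.~Specter, \emph{Pseudorepresentations of weight one are unramified}, Algebra Number Theory \textbf{13} (2019).

\bibitem{Chenevier} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic forms and Galois representations, Vol.~1, London Math. Soc. Lecture Note Ser. \textbf{414} (2014).

\bibitem{Coleman} R.~Coleman, \emph{Hodge--Tate periods and $p$-adic abelian integrals}, Invent. Math. \textbf{78} (1984).

\bibitem{CV} R.~Coleman and J.~F.~Voloch, \emph{Companion forms and Kodaira--Spencer theory}, Invent. Math. \textbf{110} (1992).

\bibitem{Colmez} P.~Colmez, \emph{Repr\'esentations de $\GL_2(\Q_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque \textbf{330} (2010).

\bibitem{CW} P.~Colmez and S.~Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, arXiv:2104.09200.

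\bibitem{Emerton} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$}, preprint (2011).

\bibitem{EP} M.~Emerton and V.~Pa\v{s}k\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, arXiv:1809.06598.

\bibitem{Fontaine} J.-M.~Fontaine, \emph{Repr\'esentations $p$-adiques des corps locaux I}, in The Grothendieck Festschrift, Vol.~II, Progr. Math. \textbf{87} (1990).

\bibitem{Gross} B.~Gross, \emph{A tameness criterion for Galois representations associated to modular forms (mod $p$)}, Duke Math. J. \textbf{61} (1990).

\bibitem{Howe} S.~Howe, \emph{The completed Kirillov model and local-global compatibility for functions on Igusa varieties}, arXiv:2506.24089.

\bibitem{Nekovar} J.~Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).

\bibitem{Saito} T.~Saito, \emph{Modular forms and $p$-adic Hodge theory}, Invent. Math. \textbf{129} (1997).

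\bibitem{ScholzeSurvey} P.~Scholze, \emph{Perfectoid spaces: a survey}, in Current Developments in Mathematics 2012, International Press (2013).

\bibitem{ScholzeLT} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem{WWE} P.~Wake and C.~Wang-Erickson, \emph{Ordinary pseudorepresentations and modular forms}, Proc. Amer. Math. Soc. Ser. B \textbf{4} (2017).

\bibitem{WE} C.~Wang-Erickson, \emph{Algebraic families of Galois representations and moduli spaces}, Math. Ann. \textbf{371} (2018).

\end{thebibliography}

\end{document}
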